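\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}

\newcommand{\val}{\mathsf{val}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The $k$-Clique Conjecture behind the\\ Hardness of RNA Folding Is False}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $k$-clique in a graph is a set of $k$ pairwise adjacent vertices. Ne\v{s}et\v{r}il and Poljak (1985) showed how to detect one in $n^{\omega k/3+O(1)}$ time, where $\omega$ is the exponent of matrix multiplication. The $k$-clique conjecture says that the coefficient $\omega/3$ cannot be lowered. It underlies the known lower bounds with exponent $\omega$ for context-free parsing, Dyck edit distance and RNA folding, including Chang's bound for four symbols. We disprove the conjecture. For every sufficiently large constant $k$, we count $k$-cliques deterministically in $O(n^{(\omega/3-10^{-9})k})$ time. This holds whatever the value of $\omega$ is, even if $\omega=2$. If $\omega>2$, there is a polynomial improvement already for $k=9$.

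We also consider the maximum cut problem on $m$ vertices and Max-2-SAT on $m$ variables. Both can be solved in $2^{(\omega/3-10^{-9})m}\cdot m^{O(1)}$ time, which improves the bound of Williams (2005).
\end{abstract}

\section{Introduction}

In the \emph{$k$-clique} problem we are given a graph on $n$ vertices and must decide whether some $k$ of them are pairwise adjacent. Throughout the paper $k$ is a constant.

Exhaustive search takes $O(n^k)$ time. Ne\v{s}et\v{r}il and Poljak~\cite{NP85} divided the $k$ vertices into three groups and reduced the problem to one matrix product. This takes $n^{\omega k/3+o(1)}$ time when $3$ divides $k$. Eisenbrand and Grandoni~\cite{EG04} treated the other values of $k$ with rectangular matrix multiplication. To our knowledge, every later improvement of the exponent has come from faster matrix multiplication, most recently from the bound $\omega\le 9/4$~\cite{OpenAI26}. Within the model of tensor networks, counting $k$-cliques requires $\Omega(n^{2k/3})$ operations~\cite{AKK22}, which matches the algorithm if $\omega=2$.

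\subsection{Conditional Lower Bounds}

The lack of progress led to the following assumption, which we state in the form used in~\cite{Chang16}.

\begin{conjecture}[$k$-clique Conjecture]\label{conj}
For every $\epsilon>0$ there are arbitrarily large $k$ for which $k$-clique has no $O(n^{(\omega-\epsilon)k/3})$-time algorithm.
\end{conjecture}

Abboud, Backurs, and Vassilevska Williams~\cite{ABV15} deduced from it that Valiant's context-free parser is optimal. They obtained the same lower bound for Dyck edit distance and for RNA folding over a large alphabet. Here \emph{RNA folding} asks for a largest set of non-crossing pairs of complementary letters in a string. Chang reduced the alphabet to its natural size.

\begin{theorem}[\cite{Chang16}]\label{thm:chang}
An algorithm that folds every string in $\{A,C,G,U\}^N$ in time $T(N)$ yields an algorithm for $3k$-clique with running time $T(O(n^{k+1}\log n))$.
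\end{theorem}

Under Conjecture~\ref{conj}, RNA folding therefore needs $N^{\omega-o(1)}$ time. The best known upper bound is $N^{(3+\omega)/2+o(1)}$~\cite{BGSV16,CDXZ22}. The optimality of the $N^{2\omega}$ parser for tree-adjoining grammars rests on the same conjecture~\cite{BW17}.

Several related assumptions were refuted in 2026. Alman and Vassilevska Williams~\cite{AV26} beat exhaustive search for 3SUM, all-pairs shortest paths and weighted cliques. Fischer~\cite{Fis26} did so for cliques in hypergraphs; see also~\cite{ALPPW26}. The bounds of~\cite{AV26,Fis26} for cliques are slightly below $n^k$, and so they do not affect Conjecture~\ref{conj}, which concerns the much smaller bound $n^{\omega k/3}$.

\subsection{Our Contribution}

We show that Conjecture~\ref{conj} is false.

\begin{theorem}\label{thm:main}
For every constant $k\ge 10^{11}$, the $k$-cliques of a graph on $n$ vertices can be counted deterministically in $O(n^{(\omega/3-10^{-9})k})$ time.
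\end{theorem}

Matrix multiplication is used as a black box, so no future bound on $\omega$ can restore the conjecture. We have not optimized the constants. The large threshold for $k$ comes from rounding, and small cliques benefit too.

\begin{theorem}\label{thm:small}
Let $\bar\omega\in(2,3)$ satisfy $\omega\le\bar\omega$. There is an $\epsilon>0$ such that, for every $k\ge9$ divisible by $3$, the $k$-cliques can be counted deterministically in $O(n^{\bar\omega k/3-\epsilon})$ time.
\end{theorem}

For example, $9$-cliques can be counted in $O(n^{6.75-\epsilon})$ time. If $\omega>2$, one may take $\bar\omega=\omega$.

Theorem~\ref{thm:chang} remains valid as a reduction. However, the lower bound that it can give for RNA folding now has exponent at most $\omega-3\cdot10^{-9}$. We do not obtain a faster algorithm for RNA folding itself.

The proof goes as follows. View the vertices of the clique as $k$ variables, and single out two blocks $A$ and $B$ of about $k/12$ variables each. Split the others into $I$, $J$ and $K$. The classical algorithm multiplies two matrices whose outer indices are assignments to $I$ and $J$, and whose inner index is an assignment to $K\cup A\cup B$. We write this product as a sum of two parts. The first is a product with a polynomially smaller inner dimension. The second consists of a few products in which one matrix reads $A$ in place of $B$, and $B$ in place of $A$. If the edges are distributed suitably between the matrices, then each of these few products is a clique-like problem with \emph{no edges between $B$ and $K$}.

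At this point $B$ is still adjacent to two thirds of the variables, which is too many. We repeat the step with a different split. After that, $B$ can be summed out cheaply, and a problem with fewer variables remains. The first step is tuned to create so few terms that the savings of the second step pay for them.

\paragraph{Earlier Ideas.}
Three ingredients come from Fischer's algorithm for hypercliques~\cite{Fis26}: the identity that exchanges two indices at the price of a low-rank correction, the use of different evaluation orders for different terms, and the use of thin matrix products to compute the correction. According to~\cite{Fis26}, the first two also occur in a recent refutation of the Exponential Time Hypothesis. We know that work only through his account, and a statement like our Lemma~\ref{lem:swap} may appear there. To exchange almost all bits at once, we interpolate parity on a window of typical values, as Alman and Williams~\cite{AW17} did for the Walsh--Hadamard matrix. Our contribution is to use such exchanges to remove edges from the pattern, and to combine two of them so as to beat the matrix multiplication bound.

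\paragraph{Maximum Cut.}
Williams~\cite{Wil05} applied the three-group method to constraints on pairs of Boolean variables and obtained running time $2^{(\omega/3+o(1))m}$. We know of no better bound for dense instances. Our algorithm handles the weighted sums needed for his reduction.

\begin{theorem}\label{thm:cut}
Maximum cut on $m$ vertices and Max-2-SAT on $m$ variables can be solved deterministically in $2^{(\omega/3-10^{-9})m}\cdot m^{O(1)}$ time.
\end{theorem}

\section{Preliminaries}

We write $[L]=\{1,\ldots,L\}$. Logarithms are to base $2$.

\paragraph{Networks.}
Let $n=2^\ell$. A \emph{network} $\cN$ consists of a graph on a set $V$ of $k$ \emph{variables}, a function $w_v:\{0,1\}^\ell\to\mathbb{Z}$ for each variable $v$, and a function $w_{uv}:\{0,1\}^\ell\times\{0,1\}^\ell\to\mathbb{Z}$ for each edge $uv$. These functions are its \emph{weights}. Its value is
\[
\val(\cN)=\sum_{x:V\to\{0,1\}^\ell}\ \prod_{v}w_v(x_v)\prod_{uv}w_{uv}(x_u,x_v).
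\]
Parallel edges can be merged by multiplying their weights.

To count the $k$-cliques of a given graph, add isolated vertices until $n$ is a power of two. Take the complete network on $k$ variables, with every $w_v=1$ and every $w_{uv}$ equal to the adjacency matrix. Its value is $k!$ times the number of $k$-cliques.

The notation $\Ot(\cdot)$ hides factors polynomial in $\log n$ and in the bit length of the weights. Hidden constants may depend on $k$ and on the parameters $\tau$ and $\beta$ below.

\paragraph{Matrix Multiplication.}
Call $\tau\in[2,3]$ \emph{admissible} if two $N\times N$ integer matrices can be multiplied in time $N^\tau$ times a polynomial in $\log N$ and the bit length of the entries. Every $\tau\in(\omega,3]$ is admissible: take a bilinear algorithm over $\mathbb{Q}$, clear its denominators, and apply it recursively. The exponents over $\mathbb{Q}$ and $\mathbb{C}$ are equal; see~\cite[Chapter~15]{BCS97}. We fix an admissible $\tau$.

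\begin{lemma}\label{lem:mm}
If $0\le g\le\min(h,h')$, then an $n^h\times O(n^g)$ matrix and an $O(n^g)\times n^{h'}$ matrix can be multiplied in $\Ot(n^{h+h'+(\tau-2)g})$ time.
\end{lemma}
\begin{proof}
Cut both matrices into square blocks of side $\lceil n^g\rceil$. There are $O(n^{h+h'-2g})$ block products, each taking $\Ot(n^{\tau g})$ time.
\end{proof}

The next lemma is the algorithm of~\cite{NP85} with one additional set $B$, which costs nothing extra.

\begin{lemma}\label{lem:base}
Let the variables of $\cN$ be partitioned into $V_1,V_2,B,C$, where $|V_1|=|V_2|=h$ and $|B|\le|C|\le h$. If no edge joins $B$ to $C$, then $\val(\cN)$ can be computed in $\Ot(n^{2h+(\tau-2)|C|})$ time.
\end{lemma}
\begin{proof}
For assignments $x_1,x_2$ to $V_1,V_2$, let $P_C(x_1,x_2)$ be the sum, over all assignments to $C$, of the product of the weights that involve a variable of $C$. None of these weights involves $B$, and none involves both $V_1$ and $V_2$. Hence $P_C$ is the product of an $n^h\times n^{|C|}$ matrix and an $n^{|C|}\times n^h$ matrix, whose entries are products of weights. Define $P_B$ in the same way, and compute both by Lemma~\ref{lem:mm}. If $R(x_1,x_2)$ is the product of the weights within $V_1\cup V_2$, then $\val(\cN)=\sum_{x_1,x_2}R\,P_B\,P_C$.
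\end{proof}

\section{From Cliques to Smaller Matrix Products}

This section proves Theorems~\ref{thm:main} and~\ref{thm:small}. Section~\ref{ss:swap} gives an identity for inner products. Section~\ref{ss:move} uses it to remove edges from a network, and Section~\ref{ss:twice} applies this step twice. The parameters are chosen in Section~\ref{ss:time}.

For $0<\beta\le1/4$ we put
\[
\eta(\beta)=\beta\log(11/\beta),\qquad \delta(\beta)=0.7\,\beta^2 .
\]
The first number will measure how many terms we create, and the second how much we save. Both are positive and tend to $0$ with $\beta$.

\subsection{Exchanging Two Bit Strings}\label{ss:swap}

Let $\Omega=\{0,1\}^L\times\{0,1\}^L$. For $F,G:\Omega\to\mathbb{Q}$, write $\ip{F}{G}=\sum_{(a,b)\in\Omega}F(a,b)G(a,b)$. For $S\subseteq[L]$, define $G^S(a,b)=G(a^*,b^*)$, where $(a^*,b^*)$ arises from $(a,b)$ by exchanging the bits $a_p$ and $b_p$ at every position $p\notin S$. Thus a small $S$ means that nearly all bits are exchanged.

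\begin{lemma}\label{lem:swap}
Let $0<\beta\le 1/4$, $\eta=\eta(\beta)$ and $\delta=\delta(\beta)$. There are numbers $c_S$, a set $U$ of functions $u:\Omega\to\{-1,0,1\}$, and numbers $\lambda_u$ such that, for all $F$ and $G$,
\begin{equation}\label{eq:swap}
\ip{F}{G}=\sum_{|S|\le\beta L}c_S\ip{F}{G^S}+\sum_{u\in U}\lambda_u\ip{F}{u}\ip{G}{u}.
\end{equation}
Moreover, the following statements hold.
\begin{enumerate}
\item $\sum_{|S|\le\beta L}4^{|S|}\le2^{\eta L}$.
\item $|U|\le2\cdot2^{(2-\delta)L}$. Each $u\in U$ has at most $2^L$ nonzero values, which can be listed in $2^LL^{O(1)}$ time.
\item All $c_S$ and $\lambda_u$ are integer multiples of $2^{-L}$ of absolute value $2^{O(L)}$. These numbers and a description of each member of $U$ can be computed in total time $4^LL^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions of one pair of bits have the orthogonal basis
\[
e_{00},\qquad e_{11},\qquad e_{01}+e_{10},\qquad e_{01}-e_{10},
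\]
where $e_{xy}$ is the indicator of $(x,y)$. Exchanging the two bits fixes the first three functions and negates the fourth. Choosing one of the four at each position and taking the product gives an orthogonal basis $\mathcal{U}$ of the functions on $\Omega$. Each $u\in\mathcal{U}$ has values in $\{-1,0,1\}$, and the size $\ip{u}{u}$ of its support is a power of two that is at most $2^L$. Let $T(u)$ be the set of positions at which the fourth function was chosen. Then
\begin{equation}\label{eq:eigen}
u^S=(-1)^{|T(u)|}\,(-1)^{|S\cap T(u)|}\,u .
\end{equation}

Put $d=\lfloor\beta L\rfloor$ and $r_0=\lceil(1/4-\beta/2)L\rceil$, and consider the polynomial
\[
f(r)=(-1)^{r_0}\sum_{j=0}^{d}(-2)^j\binom{r-r_0}{j}.
\]
By the binomial theorem, $f(r)=(-1)^r$ for $r=r_0,\ldots,r_0+d$. This range contains every integer $r$ with $|r-L/4|\le\beta L/2$. Since $f$ has degree at most $d$, the function $T\mapsto f(|T|)$ on subsets of $[L]$ has the Fourier expansion
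\[
f(|T|)=\sum_{|S|\le d}c_S(-1)^{|S\cap T|},\qquad
c_S=2^{-L}\sum_{T\subseteq[L]}f(|T|)(-1)^{|S\cap T|}.
\]
Let $U$ consist of the $u\in\mathcal{U}$ with $\bigl||T(u)|-L/4\bigr|>\beta L/2$. For every $u\in\mathcal{U}$ define
\[
\lambda_u=\frac{1-(-1)^{|T(u)|}f(|T(u)|)}{\ip{u}{u}} .
\]
Then $\lambda_u=0$ for $u\notin U$. By linearity, it suffices to check~\eqref{eq:swap} when $G$ is a basis function $u$. By~\eqref{eq:eigen}, the first sum equals $(-1)^{|T(u)|}f(|T(u)|)\ip{F}{u}$. By orthogonality, the second equals $\lambda_u\ip{u}{u}\ip{F}{u}$. They add up to $\ip{F}{u}$, as required.

For the first statement, we have
\[
\sum_{j\le\beta L}\binom Lj4^j\le(4/\beta)^{\beta L}\sum_{j}\binom Lj\beta^j\le(4e/\beta)^{\beta L}\le2^{\eta L}.
\]
For the second, note that $|T(u)|$ is binomially distributed with parameters $L$ and $1/4$ when $u$ is uniform in $\mathcal{U}$. Hoeffding's inequality gives $|U|\le4^L\cdot2e^{-\beta^2L/2}\le2\cdot2^{(2-\delta)L}$. The support of $u$ is a Cartesian product and is easy to list. For the third, $f(r)$ is an integer of absolute value $2^{O(L)}$ for $r=0,\ldots,L$, and all the formulas above can be evaluated directly.
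\end{proof}

\subsection{Moving Edges away from a Block}\label{ss:move}

\begin{lemma}\label{lem:move}
Let $0<\beta\le1/4$, $\eta=\eta(\beta)$ and $\delta=\delta(\beta)$. Let the variables of $\cN$ be partitioned into $A,B,I,J,K$, where
\[
|A|=|B|=t\ge1,\qquad |I|=|J|=h\ge2t,\qquad g:=|K|+(2-\delta)t\le h .
\]
In time $\Ot(n^{2h+(\tau-2)g}+n^{2+\eta t})$ we can compute a number $\rho$, and $M\le n^{\eta t}$ numbers $\mu_1,\ldots,\mu_M$ and networks $\cN_1,\ldots,\cN_M$ on the same variables, such that
\[
\val(\cN)=\rho+\sum_{q=1}^M\mu_q\,\val(\cN_q).
\]
Each $\cN_q$ has the following two properties.
\begin{description}
\item[(P1)] No edge joins $B$ to $K$.
\item[(P2)] Every edge between $B$ and $I$ is also an edge of $\cN$.
\end{description}
The bit length of the weights grows by at most a constant factor.
\end{lemma}
\begin{proof}
Order the variables within $A$ and within $B$. Assignments to these blocks are then strings $a,b\in\{0,1\}^L$ with $L=t\ell$, so that $2^L=n^t$. We write $i,j,z$ for assignments to $I,J,K$. Distribute the weights among three products.
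\begin{itemize}
\item $R(i,j)$ contains all weights that involve only variables of $I\cup J$.
\item $G_{j,z}(a,b)$ contains the edges between $J$ and $K\cup A\cup B$, and the edges between $K$ and $B$.
\item $F_{i,z}(a,b)$ contains the rest. These are the edges between $I$ and $K\cup A\cup B$, and all weights within $K\cup A\cup B$ except the edges between $K$ and $B$.
\end{itemize}
Then $\val(\cN)=\sum_{i,j,z}R(i,j)\ip{F_{i,z}}{G_{j,z}}$. We apply~\eqref{eq:swap} to each inner product and treat its two sums separately. Computing the coefficients takes $\Ot(n^{2t})$ time, and their denominators are handled by scaling with $2^L$.

\paragraph{The Exchanged Terms.}
Fix $S$ with $|S|\le\beta L$, and fix $\alpha,\alpha'\in\{0,1\}^S$. Consider the part of
\[
\sum_{i,j,z}R(i,j)\sum_{a,b}F_{i,z}(a,b)\,G_{j,z}(a^*,b^*)
\]
in which $a$ agrees with $\alpha$ and $b$ agrees with $\alpha'$ on $S$. Here $a^*$ is $b$ with its bits in $S$ overwritten by $\alpha$, and $b^*$ is $a$ with its bits in $S$ overwritten by $\alpha'$. So the value that $G$ reads for the $p$th variable of $A$ is a fixed function of the $p$th variable of $B$ alone, and vice versa.

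This part is therefore the value of a network. The weights in $R$ and $F$ are unchanged. An edge in $G$ that ended at the $p$th variable of $A$ now ends at the $p$th variable of $B$, and vice versa, with its weight composed with the fixed function. The conditions imposed by $\alpha$ and $\alpha'$ are $0/1$ weights on single variables.

We take this network as one of the $\cN_q$, with $\mu_q=c_S$. It can be written down in $\Ot(n^2)$ time. By Lemma~\ref{lem:swap}(1), there are at most $n^{\eta t}$ choices of $(S,\alpha,\alpha')$.

An edge of $\cN_q$ with an end in $B$ either belongs to $F$, or comes from an edge in $G$ with an end in $A$. No edge in $F$ joins $B$ to $K$, and every edge in $G$ with an end in $A$ has its other end in $J$. This proves (P1) and (P2).

\paragraph{The Low-Rank Term.}
What remains is
\[
\rho=\sum_{i,j}R(i,j)\sum_{z}\sum_{u\in U}\lambda_u\,\widehat F(i;z,u)\,\widehat G(j;z,u),
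\]
where $\widehat F(i;z,u)=\ip{F_{i,z}}{u}$ and $\widehat G(j;z,u)=\ip{G_{j,z}}{u}$. By Lemma~\ref{lem:swap}(2), there are at most $2n^g$ pairs $(z,u)$. Given $\widehat F$ and $\widehat G$, the inner sums for all $(i,j)$ form one matrix product. Lemma~\ref{lem:mm} then gives $\rho$ in $\Ot(n^{2h+(\tau-2)g})$ time.

We must compute $\widehat F$ without writing down all of $F$. Split $I$ into $I'$ and $I''$, each with at least $t$ variables. Since $F$ contains no edge within $I$, it factors as
\[
F_{i,z}(a,b)=F'_{i',z}(a,b)\,F''_{i'',z}(a,b),
\]
where $i',i''$ are the restrictions of $i$ to $I',I''$, and both factors are products of weights. For a fixed pair $(z,u)$,
\[
\widehat F(i',i'';z,u)=\sum_{(a,b):\,u(a,b)\ne0}\bigl(u(a,b)\,F'_{i',z}(a,b)\bigr)\cdot F''_{i'',z}(a,b).
\]
As $i'$ and $i''$ vary, this is a matrix product with outer dimensions $n^{|I'|}$ and $n^{|I''|}$ and inner dimension at most $n^t$. Each of the two matrices has at most $n^h$ entries, which we compute directly. By Lemma~\ref{lem:mm}, the product takes $\Ot(n^{h+(\tau-2)t})$ time. The total over all pairs $(z,u)$ is $\Ot(n^{g+h+(\tau-2)t})$, which is within the claimed bound because $t\le g\le h$. Since $G$ contains no edge within $J$, we can compute $\widehat G$ in the same way.
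\end{proof}

\subsection{Separating a Block in Two Steps}\label{ss:twice}

\begin{lemma}\label{lem:twice}
Let $\cN$ have $k$ variables. For $s=1,2$, let $A,B,I_s,J_s,K_s$ be a partition that satisfies the hypotheses of Lemma~\ref{lem:move}, with parameters $t,\beta_s,h_s,g_s$. Write $\eta_s=\eta(\beta_s)$. Suppose that $K_1\subseteq I_2$, and that there are integers $g_3,h_3$ with
\[
k=t+g_3+2h_3,\qquad t\le g_3\le h_3,\qquad g_3\le|K_1|+|K_2|.
\]
Put $e_s=2h_s+(\tau-2)g_s$ for $s=1,2,3$. Then $\val(\cN)$ can be computed in time
\[
\Ot\bigl(n^{e_1}+n^{\eta_1t+e_2}+n^{(\eta_1+\eta_2)t+e_3}\bigr).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:move} to $\cN$ with the first partition. This gives at most $n^{\eta_1t}$ networks, which by (P1) have no edges between $B$ and $K_1$. Apply Lemma~\ref{lem:move} to each of them with the second partition. This gives at most $n^{(\eta_1+\eta_2)t}$ networks. They have no edges between $B$ and $K_2$ by (P1), and none between $B$ and $K_1\subseteq I_2$ by (P2).

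The sets $K_1$ and $K_2$ are disjoint, so we can choose $C\subseteq K_1\cup K_2$ with $|C|=g_3$. Split the $2h_3$ variables outside $B\cup C$ into two halves, and evaluate each final network by Lemma~\ref{lem:base}. The time for writing down the networks is dominated by the stated terms, since $e_2,e_3\ge2$.
\end{proof}

\subsection{Calculating the Running Time}\label{ss:time}

We write $\delta_s=\delta(\beta_s)$ below.

\begin{lemma}\label{lem:time}
The value of any network with $k$ variables can be computed in time
\[
\Ot\bigl(n^{(\tau/3-1.5\cdot10^{-9})k+38}\bigr).
\]
\end{lemma}
\begin{proof}
Add at most $35$ isolated variables, each weighted by the indicator of a single value, so that there are $12t$ variables and $3$ divides $t$. The value of the network is unchanged. Take $\beta_1=1/5000$ and $\beta_2=1/12$. Since $55000<2^{16}$ and $132<2^{7.2}$, we have
\[
\eta_1<0.0032,\qquad \eta_2<0.6,\qquad
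\tfrac23\delta_1>1.8\cdot10^{-8},\qquad \tfrac23\delta_2>0.00324 .
\]
For $s=1,2$, let $h_s=\lceil(4-\delta_s/3)t\rceil$ and $|K_s|=10t-2h_s$. Then
\[
3t\le h_s\le4t,\qquad 2t\le|K_s|\le3t,\qquad g_s=(12-\delta_s)t-2h_s\le h_s .
\]
So the hypotheses of Lemma~\ref{lem:move} hold, and we can choose the partitions with $K_1\subseteq I_2$. Take $g_3=h_3=11t/3$, which is at most $4t\le|K_1|+|K_2|$.

Now Lemma~\ref{lem:twice} applies, and $e_s\le\tau h_s$ for each $s$. Using $2\le\tau\le3$, we bound its three exponents by
\begin{align*}
e_1&\le4\tau t-\tfrac23\delta_1t+3,\\
\eta_1t+e_2&\le4\tau t-\bigl(\tfrac23\delta_2-\eta_1\bigr)t+3,\\
(\eta_1+\eta_2)t+e_3&\le4\tau t-\bigl(\tfrac23-\eta_1-\eta_2\bigr)t .
\end{align*}
The three savings per unit of $t$ exceed $1.8\cdot10^{-8}$, $4\cdot10^{-5}$ and $0.06$, respectively. Each exponent is thus at most $4\tau t-1.8\cdot10^{-8}t+3$. The claim follows from $k\le12t\le k+35$.
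\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\tau=\omega+3\cdot10^{-10}$. For $k\ge10^{11}$, the exponent in Lemma~\ref{lem:time} is
\begin{equation}\label{eq:final}
(\omega/3-1.4\cdot10^{-9})k+38\le(\omega/3-10^{-9})k-1 .
\end{equation}
The clique network has $0/1$ weights, so the factors hidden by $\Ot$ are polylogarithmic in $n$ and are absorbed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $\theta=\bar\omega-2>0$. Choose $\beta_2$ with $\eta_2\le\theta/4$, and then $\beta_1$ with $\eta_1\le\theta\delta_2/2$. In particular, $\eta_1\le\theta/4$. Put $\epsilon=\frac12\min(\theta\delta_1,\theta\delta_2/2)$, which does not depend on $k$.

Let $k=3h$ with $h\ge3$, and choose $\tau\in(\bar\omega,3]$ with $(\tau-\bar\omega)h<\epsilon$. We use Lemma~\ref{lem:twice} with
\[
t=1,\qquad h_1=h_2=h_3=h,\qquad |K_1|=|K_2|=h-2,\qquad g_3=h-1 .
\]
Here $g_s=h-\delta_s$ for $s=1,2$. We can take $K_1\subseteq I_2$, and $g_3\le|K_1|+|K_2|$ holds because $h\ge3$. As $\tau-2\ge\theta$, the three exponents are at most
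\[
\tau h-\theta\delta_1,\qquad \tau h-\theta\delta_2/2,\qquad \tau h-\theta/2 .
\]
Each is at most $\tau h-2\epsilon$, which is strictly less than $\bar\omega h-\epsilon$.
\end{proof}

\section{The Maximum Cut Problem}

Maximum cut and Max-2-SAT are special cases of the following problem. We are given $m$ Boolean variables and $m^{O(1)}$ constraints, each on at most two variables, and we want to satisfy as many constraints as possible. We follow the reduction of Williams~\cite{Wil05}.

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $k=10^{11}$ and $\ell=\lceil m/k\rceil$. Add unused Boolean variables until there are $k\ell$, and divide them into $k$ groups of size $\ell$. Each group becomes one variable of a complete network with $n=2^\ell$.

Put $\xi=2^{k\ell+1}$. Let $w_v(x_v)=\xi^{r}$, where $r$ is the number of constraints within group $v$ that $x_v$ satisfies. Define $w_{uv}(x_u,x_v)$ in the same way from the constraints that have one variable in each of the two groups. The value of the network is $\sum_r N_r\xi^r$, where $N_r$ is the number of assignments that satisfy exactly $r$ constraints. Since $N_r<\xi$, the optimum is the position of the leading digit of this value in base $\xi$.

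The weights have $m^{O(1)}$ bits, and $n^k\le2^{m+k}$. Lemma~\ref{lem:time} and~\eqref{eq:final} give the stated running time.
\end{proof}

\section{Conclusion}

We have shown that the reduction of Ne\v{s}et\v{r}il and Poljak is not optimal for any value of $\omega$. Lemma~\ref{lem:time} also applies with $\tau=3$, where it gives $O(n^{(1-10^{-9})k})$ time for large $k$ using only schoolbook matrix multiplication. That algorithm relies on cancellation, so we do not claim that it refutes the informal version of the conjecture for combinatorial algorithms.

Our saving is very small. The main open problem is to find the true coefficient of $k$ in the exponent, and in particular to decide whether it is positive. It is also open whether RNA folding or context-free parsing can be done in $O(N^{\omega-\epsilon})$ time. Our method needs every matrix entry to be a product of weights on pairs of variables, and the tables that arise in parsing have no such form in general. A lower bound with exponent $\omega$ for these problems will need a different assumption.

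\end{document}
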